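\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{introrem}{Remark}
\newtheorem{introex}{Example}

\def\on{\operatorname}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\on{GL}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Rad}{\on{Rad}}
\newcommand{\MTM}{\on{MTM}}
\newcommand{\MTS}{\on{MTS}}
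\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tZ}{\widetilde{Z}}

\title{Poisson structures and symplectic leaves on the moduli of perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex projective variety, possibly singular, with an algebraic Whitney stratification. We prove that the normalization of the good moduli space of perverse sheaves on $X$ is a Poisson variety, with finitely many symplectic leaves for each choice of eigenvalues of the microlocal monodromy. The normalized moduli spaces of perverse sheaves with prescribed monodromy have symplectic singularities. The same results hold for character varieties of smooth quasi-projective varieties of any dimension. The proof combines a twisted Radon transform with two symmetries of the formal germs of the moduli space, which come from mixed twistor theory.
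\end{abstract}

\tableofcontents

\section{Introduction}

The character variety of a punctured Riemann surface is a Poisson variety, and its symplectic leaves are found by prescribing the monodromy around the punctures \cite{Gol84,GHJW97,FR99}. The resulting varieties are a basic source of symplectic singularities \cite{BS23,ST22,Shu26,Su26}. Recall from \cite{Bea00} that a normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form which extends to a regular form on a resolution. Such singularities are rational and Gorenstein.

In higher dimension, Pantev--To\"en \cite{PT21} construct shifted Poisson structures on derived stacks of local systems, and Christ--Lampetti \cite{CL26} do so for constructible and perverse sheaves. Kuo--Li \cite{KL24} give a related microlocal construction. Much less is known about the leaves. In \cite{PT21} they are constructed when the divisor at infinity has at most double crossings, under a strictness condition on the monodromy. In \cite{CL26} they are constructed for the stratification by a smooth submanifold of real codimension $2$. That paper ends with the problem of treating other stratifications, which it leaves open already for two intersecting divisors.

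We solve this problem at the level of good moduli spaces, for every algebraic Whitney stratification $P$ of every complex projective variety $X\subset\PP^N$. Let $M$ be the reduced good moduli space of $P$-constructible perverse sheaves of complex vector spaces \cite{Lam25,LP26}. Its points are the semisimple perverse sheaves. For each stratum $S$, the vanishing cycles of a perverse sheaf $F$ at a Morse point on $S$ form a vector space with a monodromy operator $T_S(F)$, the \emph{microlocal monodromy}. The characteristic polynomials of these operators define a morphism $\chi\colon M\to B$.

\begin{introthm}[Theorem \ref{thm:poisson}]\label{intro:1}
The normalization $\widetilde M$ of $M$ carries an algebraic Poisson structure, depending only on the embedding $X\subset\PP^N$, with the following properties.
\begin{enumerate}[(i)]
\item Every fiber of $\chi\colon\widetilde M\to B$ meets each connected component of $\widetilde M$ in a finite union of symplectic leaves. The leaves are smooth locally closed algebraic subvarieties.
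\item The leaves are the orbits of the local flows of all vector fields tangent to the fibers of $\chi$. In particular, they do not depend on the embedding.
\item The normalization of the closure of each leaf has symplectic singularities.
\end{enumerate}
\end{introthm}

\begin{introrem}
The Poisson structure of Theorem \ref{intro:1} is unshifted in every dimension, and $X$ need not be a manifold. On the other hand, it uses a projective embedding, and it lives on the normalized classical moduli space. We do not construct shifted symplectic derived stacks, and we do not compare our bracket with the shifted bracket of \cite{CL26}.
\end{introrem}

We can also prescribe conjugacy classes. For a tuple $\lambda=(\lambda_S)$ of invertible matrices, let $M_\lambda\subset M$ be the closed subset on which each $T_S(F)$ lies in the closure of the conjugacy class of $\lambda_S$. Let $M^\circ_\lambda\subset M_\lambda$ be the open subset on which $F$ is simple and each $T_S(F)$ is conjugate to $\lambda_S$. Both are given the reduced structure.

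\begin{introthm}[Theorem \ref{thm:prescribed}]\label{intro:2}
For every $\lambda$, the normalization of $M_\lambda$ has symplectic singularities. In particular, it is Gorenstein with rational singularities, and all irreducible components of $M_\lambda$ have even dimension. The normalization of $M_\lambda^\circ$ is smooth and symplectic.
\end{introthm}

\begin{introex}
Let $X$ be smooth and stratified by a normal crossing divisor, as in the closing problem of \cite{CL26}. There is one operator $T_S$ for each stratum, including the crossings. Theorems \ref{intro:1} and \ref{intro:2} apply with any number of branches through a point and with arbitrary Jordan types.
\end{introex}

The same proof treats local systems, with no condition on the crossings at infinity and no strictness hypothesis.

\begin{introthm}[Theorems \ref{thm:poisson} and \ref{thm:prescribed}]\label{intro:3}
Let $U$ be a smooth dense open subset of a connected normal projective variety $X\subset\PP^N$ of positive dimension. Let $M$ be the reduced $\GL_r$-character variety of $\pi_1(U)$, and let $T_S$ be the local monodromy around a prime divisor $S\subset X\setminus U$. Then the conclusions of Theorems \ref{intro:1} and \ref{intro:2} hold for $M$.
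\end{introthm}

For compact K\"ahler manifolds, where there is no monodromy to prescribe, the symplectic form on the smooth part of the character variety goes back to Fujiki \cite{Fuj91} and Karshon \cite{Kar92}. The last assertion of Theorem \ref{intro:2} is an analogue of Verbitsky's desingularization theorem for hyperk\"ahler varieties \cite{Ver99}.

The proof starts by mapping $M$ to the character variety of a curve, which gives a two-form along the fibers of $\chi$. Since $M$ can be very singular, the difficulty is to show that this form is non-degenerate on enough subvarieties and that its inverse has no poles. We use two symmetries of each formal germ of $M$. The first is a contracting action of $\mathbb G_m$. Comparing these actions at nearby points shows that the vector fields tangent to $\chi$ have finitely many orbits in each fiber. The second is an antilinear automorphism with a positivity property, which forces these orbits to be symplectic. Their dimensions are then even, so the inverse of the form is regular outside codimension two.

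Several ingredients are adapted from earlier work. Mixed twistor structures on deformation rings of local systems are due to Simpson \cite{Sim97} and Bakker--Brunebarbe--Tsimerman \cite{BBT24}, and rest on the theory of Sabbah and Mochizuki. Reading a polarization from the fibers at $\pm1$ of the twistor line is the viewpoint of Wei--Yang \cite{WY21}. Our transform is a variant of those in \cite{Bry86,Kat96,DE03}, using cyclic covers as in \cite{CT99}. The formula for the two-form is that of \cite{GHJW97,AMM98}, with triangular boundary data as in \cite{Mel19}.

\subsection*{Organization of the paper}

Section \ref{sec:curve} constructs the functor to local systems on a curve. Section \ref{sec:twistor} produces the two formal symmetries, and is the only place where Hodge theory is used. Section \ref{sec:form} defines the two-form and studies its specializations. The main theorems are proved in Section \ref{sec:leaves}.

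\section{From perverse sheaves to local systems on a curve}\label{sec:curve}

We fix the setting in Section \ref{subsec:moduli}. In Section \ref{subsec:radon}, we construct an exact functor which turns microlocal monodromy into monodromy around the punctures of a curve.

\subsection{Moduli of perverse sheaves and microlocal monodromy}\label{subsec:moduli}

\begin{recollection}
Let $X\subset\PP^N$ be a closed subvariety with a finite algebraic Whitney stratification $P$ with connected strata. Let $\mathcal A$ be the category of $P$-constructible perverse sheaves for the middle perversity, with finite-dimensional stalks. We regard them as sheaves on $Y=\PP^N$. The flat families of objects of $\mathcal A$ form an algebraic stack \cite{HPT26}. It has a good moduli space $\mathbf M$ whose points are the semisimple objects \cite{Lam25}, and whose connected components are quasi-affine of finite type \cite{LP26}. We put $M=\mathbf M_{\mathrm{red}}$.

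Write $F^\dagger$ for the complex conjugate of the Verdier dual of $F$. Duality commutes with extension of scalars, so $\dagger$ is an antilinear involution of $M$.
\end{recollection}

\begin{definition}
Let $x$ be a general point of a stratum $S$. Let $\varphi$ be a holomorphic germ on $Y$ vanishing at $x$, such that $d\varphi(x)$ is a general conormal vector to $S$ and $\varphi|_S$ has a non-degenerate critical point at $x$. For $F\in\mathcal A$, the perverse vanishing cycles $\phi_\varphi F$ form a vector space supported at $x$. We denote its dimension by $m_S(F)$ and its monodromy by $T_S(F)$.
\end{definition}

The conjugacy class of $T_S(F)$ is independent of the choices. The integers $m_S(F)$ are the multiplicities of the characteristic cycle, so they are locally constant in families. See \cite{GM88,KS90}. If $S$ is open in the support of $F$, then $m_S(F)>0$ and $T_S(F)=(-1)^{\dim S}$.

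\begin{notation}
We call the above the \emph{perverse setting}. In the \emph{open setting} of Theorem \ref{intro:3}, we put $Y=U$ and let $\mathcal A$ be the category of local systems on $U$, placed in perverse degree. The letter $S$ then runs over the prime divisors in $X\setminus U$. All statements below refer to both settings unless we say otherwise.
\end{notation}

\subsection{A twisted Radon transform}\label{subsec:radon}

\begin{construction}\label{con:Phi}
We define a smooth connected curve $C=\overline C\setminus\Sigma$ and a functor $\Phi\colon\mathcal A\to\on{Loc}(C)$. In the open setting, $\overline C$ is a general linear section of $X$ of dimension one, $C=\overline C\cap U$, and $\Phi$ is restriction.

In the perverse setting, let $E$ be the vector space of cubic forms on $\CC^{N+1}$. Evaluation embeds $\mathbb V=(\CC^{N+1}\setminus0)/\mu_3$ as a closed cone in $E^*\setminus0$. It is a $\CC^*$-bundle $q\colon\mathbb V\to\PP^N$. A nontrivial character of $\mu_3$ gives a rank one local system $\mathcal K$ on $\mathbb V$. Let $G(F)$ be the extension by zero of $q^*F[1]\otimes\mathcal K$ to $E^*$, and let $\Rad(F)$ be its Fourier--Sato transform, shifted by $\dim E$.

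The local system $\mathcal K$ has no cohomology on the fibers of $q$. Hence the $!$- and $*$-extensions across the origin agree. The Fourier--Sato transform is an equivalence on monodromic perverse sheaves \cite{Bry86,KS90}. It follows that $\Rad\colon\mathcal A\to\on{Perv}(E)$ is exact, fully faithful, and preserves simple objects.

For the same reason, $G(F)$ has no compactly supported cohomology on $\{s=0\}$ for $s\in E$. The transform is therefore computed on the affine hyperplanes $\{s=1\}$. That is,
\begin{equation}\label{eq:radon}
\Rad(F)=\on{pr}_{E,!}(F\otimes\mathcal L)[\dim E].
\end{equation}
Here $\mathcal L$ is the local system on $\{(x,s)\in\PP^N\times E\mid s(x)\neq0\}$ obtained by evaluating $\mathcal K$ at the point over $x$ where $s=1$. Its monodromy around $\{s(x)=0\}$ is a primitive cube root of unity $\zeta$.

Let $E^\circ\subset E$ be the open set of cubics whose zero locus is transverse to all strata. By Thom's isotopy lemma, $\Rad(F)[-\dim E]$ is a local system on $E^\circ$. Choose a general affine line $s_t=s_0-ts_1$ in $E$, let $C$ be its intersection with $E^\circ$, and let $\Phi(F)$ be the restriction of this local system to $C$. Thus
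\[
\Phi(F)_t=H^0_c\big(X\setminus\{s_t=0\},F\otimes\mathcal L\big).
\]
\end{construction}

We write $\Gamma=\pi_1(C)$ and $Q=\coprod_r\on{Hom}(\Gamma,\GL_r)/\!\!/\GL_r$. For $c\in\Sigma$, let $T_c(F)$ be the monodromy of $\Phi(F)$ around $c$.

\begin{proposition}\label{prop:Phi}
The functor $\Phi$ is exact and has the following properties.
\begin{enumerate}[(1)]
\item If $F$ is simple, then $\Phi(F)$ is simple and $\Ext^1(F,F)\to H^1(C,\End\Phi(F))$ is injective.
\item It induces a morphism of moduli stacks, and a morphism $f\colon M\to Q$ commuting with $\dagger$.
\item In the open setting, $\Sigma$ is a disjoint union of nonempty sets $\Sigma_S$, and $T_c$ is conjugate to $T_S$ for $c\in\Sigma_S$. In the perverse setting, $\Sigma\setminus\{\infty\}$ is a disjoint union of nonempty sets $\Sigma_S$, the operator $T_\infty$ is a fixed scalar, and
\[
T_c|_{\on{im}(T_c-1)}\ \text{ is conjugate to }\ \zeta T_S\qquad\text{for }c\in\Sigma_S.
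\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the open setting, $\overline C$ meets every boundary divisor, and does so transversally at general points. The map $\Gamma\to\pi_1(U)$ is surjective by the Lefschetz theorem \cite{GM88}. All assertions follow.

Consider the perverse setting. Cubics realize arbitrary $2$-jets at one point and arbitrary $1$-jets at two points. A dimension count therefore shows that the cubics tangent to $S$ form, up to closure, an irreducible hypersurface $\Delta_S\subset E$. It also shows that a general member of $\Delta_S$ has exactly one point of tangency with the strata, and that this tangency is of Morse type. Let $\Sigma_S$ be the intersection of our line with $\Delta_S$. The singular supports of all the $\Rad(F)$ lie in one conic Lagrangian variety, for which the line is non-characteristic. So the restriction $K(F)$ of $\Rad(F)[1-\dim E]$ to the line is perverse, and $K$ is exact.

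Let $c\in\Sigma_S$, with point of tangency $x$. Since the line is general, $s_1(x)\ne0$. Put $\varphi=s_0/s_1-c$ and $u=s_t/s_1$, so that $t-c=\varphi-u$. Near $(x,c)$, the extension by zero of $F\otimes\mathcal L$ is the external product of $F$ with the Kummer sheaf of monodromy $\zeta$ in the variable $u$. At all other points over $c$, the function $t$ is a stratified submersion. Proper base change and the Thom--Sebastiani theorem \cite{Mas01} give
\begin{equation}\label{eq:TS}
\phi_{t-c}K(F)\simeq\phi_\varphi F,\qquad\text{with monodromy }\zeta T_S(F).
\end{equation}

Suppose that $F$ is simple, and take $S$ open in its support. The space \eqref{eq:TS} is then nonzero, with monodromy $\pm\zeta\neq1$. Nearby and vanishing cycles have the same non-unipotent part, so $\Phi(F)\ne0$. Thus the simple object $\Rad(F)$ is the intermediate extension of a simple local system on $E^\circ$. Since $\Gamma\to\pi_1(E^\circ)$ is surjective, $\Phi(F)$ is simple.

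Let $F'$ be a self-extension of $F$. Then $\Rad(F')$ has no subquotient supported outside $E^\circ$, so it is the intermediate extension of its restriction. If $\Phi(F')$ splits, then so do $\Rad(F')|_{E^\circ}$ and $\Rad(F')$. By full faithfulness, $F'$ splits. This proves (1).

For simple $F$, transversality shows that $K(F)$ is the intermediate extension of $\Phi(F)[1]$. By exactness, $K(F)$ has no punctual subquotient for any $F$. Its vanishing cycles at $c$ are therefore $\on{im}(T_c-1)$, and \eqref{eq:TS} gives the formula in (3). A loop around $\infty$ is homotopic in $E^\circ$ to a loop in a $\CC^*$-orbit, along which the monodromy is a fixed cube root of unity.

Finally, \eqref{eq:radon} commutes with derived extension of scalars. On a flat family it gives a locally constant perfect complex on $C$ whose fibers lie in a single degree, hence a local system of vector bundles. Over $C$, the $!$- and $*$-extensions across the transverse divisor $\{s_t=0\}$ agree, and $\mathcal L$ is unitary. Hence $\Phi(F^\dagger)\simeq\Phi(F)^\dagger$. This proves (2).
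\end{proof}

Put $B=\coprod_{(m_S)}\prod_S\on{Sym}^{m_S}(\CC^*)$.

\begin{corollary}\label{cor:chi}
The map $\chi\colon M\to B$ is a morphism. On each connected component of $M$, its coordinates generate the same algebra of functions as the coefficients of the characteristic polynomials of the $T_c$. On each component, the conjugacy classes of the $T_S$ determine those of the $T_c$, and $M_\lambda$ is cut out in a fiber of $\chi$ by upper bounds on the ranks of the operators $(T_c-a)^j$.
\end{corollary}

\begin{proof}
Only the perverse setting needs an argument. The rank $r$ of $\Phi(F)$ and the integers $m_S$ are constant on a component. For $c\in\Sigma_S$, Proposition \ref{prop:Phi} gives $\det(z-T_c)=(z-1)^{r-m_S}\det(z-\zeta T_S)$. It also gives
\[
\on{rk}(T_c-1)^{j+1}=\on{rk}(\zeta T_S-1)^j,\qquad \on{rk}(T_c-a)^j=\on{rk}(\zeta T_S-a)^j+r-m_S\quad(a\ne1).
\]
The closure of a conjugacy class is defined by its characteristic polynomial and by bounds on such ranks.
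\end{proof}

\section{Twistor symmetries of formal germs}\label{sec:twistor}

Section \ref{subsec:MTM} lists the results on mixed twistor modules that we use. In Section \ref{subsec:symmetries}, we deduce a statement about $M$ in which they no longer appear.

\subsection{Mixed twistor modules}\label{subsec:MTM}

\begin{recollection}[\cite{Sim97}]\label{rec:MTS}
A mixed twistor structure is a vector bundle $H$ on $\PP^1$ with a finite increasing filtration $W$ by subbundles, such that $\on{Gr}^W_iH$ is a sum of copies of $\mathcal O(i)$. These form a Tannakian category $\MTS$. The functor $\Ext^1_{\MTS}(\mathcal O,H)=H^1(\PP^1,W_0H)$ is right exact, so higher Ext groups vanish. The fibers at $\pm1$ define two fiber functors $H\mapsto H_\pm$.

The Tannaka group is an extension of the weight torus $\mathbb G_m$ by a pro-unipotent group. We may therefore fix, once and for all, a tensor isomorphism $g\colon(-)_+\to(-)_-$ and a cocharacter $w\colon\mathbb G_m\to\on{Aut}^\otimes((-)_+)$ such that $w(t)$ acts on $\on{Gr}_i^W$ by $t^{-i}$.
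\end{recollection}

For a local system $L$ on $C$, let $H^1_{\mathrm{par}}(L)$ be the image of $H^1_c(C,\End L)\to H^1(C,\End L)$. It carries the pairing $\langle u,v\rangle=\int_C\tr(u\wedge v)$.

\begin{recollection}\label{rec:MTM}
For a smooth quasi-projective variety $V$, let $\MTM(V)$ be the abelian category of algebraic, tame, purely imaginary mixed twistor modules. We have $\MTM(\mathrm{pt})=\MTS$. Specializing the twistor parameter to $\pm1$ and taking de Rham complexes gives exact faithful functors $\F\mapsto\F_\pm$ to perverse sheaves. They are exchanged by changing the sign of the parameter. We use the following results. See also \cite[\S4]{BBT24}.
\begin{enumerate}[(T1)]
\item \cite{Moc15} The six operations and their adjunctions lift to $D^b\MTM$, compatibly with $(-)_\pm$. Every object has a finite weight filtration, morphisms are strict, and pure objects are semisimple.
\item \cite{Moc07} Every simple perverse sheaf $F$ is isomorphic to $\F_+$ for a pure object $\F$ of weight $0$, given on an open subset of its support by a harmonic metric. This metric identifies $\F_-$ with $F^\dagger$.
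\item \cite{Moc15} Unipotent nearby cycles at $c\in\Sigma$ lift to an exact functor $\psi_c\colon\MTM(C)\to\MTS$. There is a natural morphism $\psi_c\otimes\mathcal O(-2)\to\psi_c$ whose fibers at $\pm1$ are fixed nonzero multiples of the logarithm of the monodromy.
\item \cite[Ch.~6]{Sab05}, \cite{Moc07} Let $L$ be a simple local system on $C$ with its pure lift. Then $H^1_{\mathrm{par}}(L)$ and $H^1_{\mathrm{par}}(L^\dagger)$ are the fibers at $\pm1$ of a pure twistor structure of weight $1$, polarized by the cup product. Explicitly, there is $\epsilon\in\CC^*$, independent of $L$, such that
\[
\langle u,(gu)^\dagger\rangle\in\epsilon\,\mathbb R_{>0}\qquad\text{for }0\neq u\in H^1_{\mathrm{par}}(L).
\]
\end{enumerate}
In (T4), $\dagger$ acts on classes as it does on first order deformations. The explicit form is the usual description of the polarization by $L^2$ harmonic forms. Up to a scalar, $g$ sends a harmonic form $u^{1,0}+u^{0,1}$ to $-u^{1,0}+u^{0,1}$, and $\dagger$ is minus the adjoint. The pairing is thus a fixed multiple of $\|u\|^2_{L^2}$.
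\end{recollection}

By (T1), for $\F,\G\in\MTM(Y)$ there are objects $\underline{\Ext}^i(\F,\G)$ of $\MTS$ with fibers $\Ext^i(\F_\pm,\G_\pm)$. Since $\Ext^2_{\MTS}=0$, the map
\begin{equation}\label{eq:ext}
\Ext^1_{\MTM(Y)}(\F,\G)\longrightarrow\on{Hom}_{\MTS}\big(\mathcal O,\underline{\Ext}^1(\F,\G)\big)
\end{equation}
is surjective. The functor $\Phi$ lifts to mixed twistor modules, compatibly with both fibers. This follows from (T1), (T2) and \eqref{eq:radon}, since $\mathcal L$ is unitary.

\subsection{The weight action and the antilinear symmetry}\label{subsec:symmetries}

\begin{notation}\label{not:y}
Let $p=[F]\in M$, and let $a$ be an eigenvalue of $T_c(F)$. Near $p$, consider the holomorphic functions
\[
y_{c,a,j}=\sum_z\log(z/a)^j,\qquad 1\leq j\leq r,
\]
where $z$ runs over the eigenvalues of $T_c$ close to $a$. The same functions serve at all nearby points of the fiber of $\chi$ through $p$. By Corollary \ref{cor:chi}, a derivation kills them if and only if it kills the coordinates of $\chi$.
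\end{notation}

\begin{proposition}\label{prop:symmetries}
For every $p=[F]\in M$, the formal germ of $M$ at $p$ carries an action of $\mathbb G_m$ and an antilinear automorphism $\sigma_p$, with the following properties.
\begin{enumerate}[(1)]
\item The weights on the maximal ideal of $\Oh_{M,p}$ are positive. The function $y_{c,a,j}$ has weight $2j$, and $\sigma_p$ sends it to a nonzero scalar times itself.
\item Both symmetries preserve the germ of every $M_\lambda$ containing $p$.
\item Write $F=\bigoplus_iF_i^{n_i}$ with $F_i$ simple and pairwise non-isomorphic, and put $p_i=[F_i]$. The map $(G_i)\mapsto\bigoplus_iG_i^{n_i}$ from $\prod_iM$ to $M$ is unramified at $(p_i)$, and it intertwines $(\sigma_{p_i})$ with $\sigma_p$.
\item Suppose that $F$ is simple, and let $0\neq u\in T_pM$ satisfy $df(u)\in H^1_{\mathrm{par}}(\Phi F)$. Then $df(d\sigma_pu)\in H^1_{\mathrm{par}}(\Phi F)$, and $\langle df(u),df(d\sigma_pu)\rangle\in\epsilon\,\mathbb R_{>0}$.
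\end{enumerate}
\end{proposition}

\begin{proof}
Fix a pure lift of weight $0$ of every simple object. Let $\F_i$ be the lift of $F_i$, and put $p_+=p$ and $p_-=p^\dagger$.

\medskip\noindent\textbf{Step 1: the algebra controlling deformations.}
Put $\cP_1=\bigoplus_i\F_i$. By \eqref{eq:ext}, we can inductively choose extensions
\[
0\to\bigoplus_i\underline{\Ext}^1(\cP_\ell,\F_i)^\vee\otimes\F_i\to\cP_{\ell+1}\to\cP_\ell\to0
\]
lifting the tautological classes. Their fibers are the iterated universal extensions. These form a projective pro-generator of the Serre subcategory generated by the $\F_{i,\pm}$. This subcategory is thus equivalent to the category of finite-dimensional continuous modules over the complete algebra $A_\pm$, with radical $J_\pm$, given by
\[
A_\pm/J_\pm^\ell=\End(\cP_{\ell,\pm})^{\mathrm{op}}.
\]
These quotients are the fibers of a projective system of algebras $\mathcal A_\ell=\underline{\Ext}^0(\cP_\ell,\cP_\ell)^{\mathrm{op}}$ in $\MTS$.

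The weights of $\underline{\Ext}^1(\F_i,\F_{i'})$ are positive. Otherwise it contains some $\mathcal O(k)$ with $k\le0$, and \eqref{eq:ext} gives a non-split extension of $\mathcal O(k)\otimes\F_i$ by $\F_{i'}$, contrary to (T1). The dual of $J_+/J_+^2$ is the sum of these Ext groups. Hence $J_+$ has negative weights.

\medskip\noindent\textbf{Step 2: a versal family.}
Let $n=\sum n_i$. Let $\rho_0\colon A_\pm\to A_\pm/J_\pm=\prod_i\CC\to\on{Mat}_n(\CC)$ be the diagonal representation with multiplicities $n_i$. Let $(R_\pm,\mathfrak m)$ be the complete local ring representing the continuous lifts $\rho$ of $\rho_0$. The ring $R_\pm/\mathfrak m^\ell$ is generated by the entries of $\rho(\alpha)-\rho_0(\alpha)$ for $\alpha\in A_\pm/J_\pm^\ell$. Its relations say that $\rho$ is unital and multiplicative, and that products of $\ell$ generators vanish. This presentation makes sense in $\MTS$ and defines an algebra $\mathcal R_\ell$ there. The objects
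\[
\G_\ell=\cP_\ell\otimes_{\mathcal A_\ell}\mathcal R_\ell^{\,n}\in\MTM(Y)
\]
have as fibers versal deformations of $F$ and $F^\dagger$.

The classifying map identifies $\Oh_{\mathbf M,p_\pm}$ with the closed subalgebra of $R_\pm$ generated by the traces $\tr\rho(\alpha)$, $\alpha\in J_\pm$. Indeed, by the slice theorem \cite[Thm.~4.12]{AHR20}, it is the ring of invariants of the automorphism group in the miniversal deformation ring. Presenting $A_\pm$ as a quotient of a completed path algebra, these invariants are generated by traces of cycles \cite{LBP90}. The ring $R_\pm$ is formally smooth over the miniversal ring.

\medskip\noindent\textbf{Step 3: the symmetries.}
Let $\tau$ be one of the tensor isomorphisms $w(t)$ or $g$. It induces algebra isomorphisms $A_+\to A_\pm$ and $R_+\to R_\pm$, and $\tau(\tr\rho(\alpha))=\tr\rho(\tau\alpha)$. So it restricts to an isomorphism $\Oh_{\mathbf M,p_+}\to\Oh_{\mathbf M,p_\pm}$, which passes to the reductions. We let $\mathbb G_m$ act through $w$. Its weights are positive by Step 1. We let $\sigma_p$ be the isomorphism from the germ at $p$ to the germ at $p^\dagger$ given by $g$, followed by $\dagger$.

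These isomorphisms have the following naturality. Let $\mathcal B$ be an Artin local algebra in $\MTS$, and let $\G$ be a $\mathcal B$-module in $\MTM(Y)$ whose fibers are flat deformations of $F$ and $F^\dagger$. Then
\begin{equation}\label{eq:natural}
\text{the classifying maps }\Oh_{\mathbf M,p_\pm}\to\mathcal B_\pm\text{ commute with }\tau.
\end{equation}
Indeed, they send $\tr\rho(\alpha)$ to the trace of $\alpha$ on the free $\mathcal B_\pm$-module $\underline{\Ext}^0(\cP_\ell,\G)_\pm$ for large $\ell$. The actions of $\mathcal A_\ell$ and $\mathcal B$ on this module are morphisms in $\MTS$.

\medskip\noindent\textbf{Step 4: monodromy.}
Twist $\Phi(\G_\ell)$ near $c$ by the pure lift of a Kummer local system of monodromy $a^{-1}$, and apply $\psi_c$. We obtain an $\mathcal R_\ell$-module in $\MTS$. Its fiber at $1$ is the generalized $a$-eigenspace of $T_c$, and its fiber at $-1$ is the generalized $\bar a^{-1}$-eigenspace. Both are free modules. Let $\nu_\pm$ be the logarithm of the unipotent part of $T_c$ on them. By (T3), $w(t)$ carries $\nu_+$ to $t^2\nu_+$, and $g$ carries $\nu_+$ to a nonzero multiple of $\nu_-$. Since $y_{c,a,j}=\tr(\nu_+^j)$, and $\dagger$ replaces $T_c$ by its inverse conjugate transpose, (1) follows.

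Suppose that $p\in M_\lambda$. By Corollary \ref{cor:chi}, the conditions defining $M_\lambda$ cut out a reduced closed substack, whose good moduli space is $M_\lambda$ \cite[Lemma 4.14]{Alp13}. The ideal of this substack in $R_+$ is $\sqrt I$, where $I$ is generated by the $y_{c,a,j}$ and by all minors of prescribed sizes of the operators $\nu_+^j$. The ideal of $M_\lambda$ at $p$ is $\sqrt I\cap\Oh_{\mathbf M,p}$. Now $w(t)$ preserves $I$, and $g$ carries $I$ to the corresponding ideal for $(M_\lambda)^\dagger$. This proves (2).

\medskip\noindent\textbf{Step 5: sums and positivity.}
Take the families of Step 2 for the individual $F_i$, and form their direct sum, with multiplicities $n_i$, over the tensor product of their base rings. Applying \eqref{eq:natural} to it proves the equivariance in (3). A tangent vector $(u_i)$ at $(p_i)$ lies in $\bigoplus_i\Ext^1(F_i,F_i)$. If $\alpha\in J_+$ is a loop at the vertex $i$ of the quiver of $A_+$, the derivative of $\tr\rho(\alpha)$ along $(u_i)$ is $n_iu_i(\alpha)$. Hence the sum map is unramified.

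Finally, let $F$ be simple. The object $\Phi(\G_2)$ is an extension of $\Phi(\F_1)$ by $\Phi(\F_1)\otimes\mathfrak m/\mathfrak m^2$ in $\MTM(C)$. Its class is a morphism $(\mathfrak m/\mathfrak m^2)^\vee\to H^1(C,\End\Phi\F_1)$ in $\MTS$. On fibers, it is the surjection onto $T_{p_\pm}\mathbf M$ followed by $df$. So $df$ commutes with $g$. By Proposition \ref{prop:Phi}, $df$ is injective and commutes with $\dagger$. Thus $df(d\sigma_pu)=(g\,df(u))^\dagger$, and (4) follows from (T4).
\end{proof}

\section{The relative two-form}\label{sec:form}

We need the two-form on $Q$ in a version that is insensitive to semisimplification and to jumps of Jordan type. We construct it in Section \ref{subsec:form} and study its specializations in Section \ref{subsec:specialization}.

\subsection{Triangular boundary data}\label{subsec:form}

\begin{construction}\label{con:form}
Present $\Gamma$ with the single relation $\prod_i[\alpha_i,\beta_i]\prod_{c\in\Sigma}\gamma_c=1$. Let $A\to O$ be a map of commutative $\CC$-algebras. The formula
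\[
(a|b)=\tr(a^{-1}da\wedge db\,b^{-1})\in\Omega^2_{O/A}
\]
defines a $2$-cocycle on $\GL_r(O)$. It gives a central extension, with product $(a,x)(b,y)=(ab,x+y+(a|b))$. Write $\tilde a=(a,0)$.

Let $\rho\colon\Gamma\to\GL_r(O)$ be a representation. Suppose given factorizations $\rho(\gamma_c)=h_cb_ch_c^{-1}$, where $b_c$ is upper triangular and its diagonal entries have zero differential. We define
\[
\omega(\rho,h)=\prod_i\big[\widetilde{\rho(\alpha_i)},\widetilde{\rho(\beta_i)}\big]\prod_c\tilde h_c\tilde b_c\tilde h_c^{-1}\ \in\ \Omega^2_{O/A}.
\]
This is compatible with maps of pairs $(A,O)$.
\end{construction}

\begin{recollection}[\cite{GHJW97}, {\cite[\S9]{AMM98}}]\label{rec:cup}
Suppose that $A=\CC$, that $O$ is smooth, and that the $b_c$ are constant. Then $\omega(\rho,h)$ is, up to a universal nonzero factor, the standard two-form on representations with fixed boundary classes. It is closed. A tangent vector determines a class in $H^1_{\mathrm{par}}$, and the value of the form on two tangent vectors is a universal nonzero multiple of the pairing $\langle-,-\rangle$ of their classes.
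\end{recollection}

\begin{lemma}\label{lem:field}
If $O$ is a field, then $\omega(\rho)=\omega(\rho,h)$ is independent of the factorizations. It is invariant under conjugation and additive in short exact sequences.
\end{lemma}

\begin{proof}
For the first assertion, let $b$ and $b'=hbh^{-1}$ be upper triangular, with diagonal entries of zero differential. We must show that $\tilde h\tilde b\tilde h^{-1}=\tilde b'$, that is, $(h|b)=(b'|h)$. If $h$ is upper triangular, both sides vanish, since $db$ and $db'$ are strictly upper triangular. If $h$ is a permutation matrix, both sides vanish since $dh=0$. In general, use the Bruhat decomposition $h=h_1\pi h_2$. The intermediate conjugates $h_2bh_2^{-1}$ and $h_1^{-1}b'h_1$ are again upper triangular, so the two cases suffice.

Conjugating $\rho$ conjugates the central element $\omega(\rho,h)$, and hence fixes it. If $\rho$ is block triangular, we can choose the $h_c$ block triangular. On such matrices the cocycle is the sum of the cocycles of the diagonal blocks.
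\end{proof}

\begin{definition}
Let $W\to M$ be a morphism from an integral variety with function field $K$. Let $K_0\subset K$ be the subfield generated by the coordinates of $\chi$. Over a finite extension $K'$ of $K$, the image in $Q$ of the generic point is the character of a representation $\rho$, and the $\rho(\gamma_c)$ are triangularizable. Their eigenvalues are algebraic over $K_0$ by Corollary \ref{cor:chi}. So $\omega(\rho)\in\Omega^2_{K'/K_0}$ is defined. By Lemma \ref{lem:field} it depends only on the character, and by Galois descent it comes from a form
\[
\omega_W\in\Omega^2_{K/K_0}.
\]
\end{definition}

\subsection{Regularity and specialization}\label{subsec:specialization}

\begin{lemma}\label{lem:valuation}
Let $O\subset K$ be the ring of a divisorial valuation with center $W_0\subset W$.
\begin{enumerate}[(1)]
\item If $K_0\subset O$, then $\omega_W\in\Omega^2_{O/K_0}$. In particular, if $W$ is smooth and maps into a fiber of $\chi$, then $\omega_W$ is a regular two-form on $W$.
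\item Let $\xi,\eta$ be $K_0$-derivations of $K$ which preserve $O$ and its maximal ideal. Then $\omega_W(\xi,\eta)\in O$. Suppose moreover that $\xi,\eta$ are regular on $W$ and that $W_0$ maps into a fiber of $\chi$. Then the residue class of $\omega_W(\xi,\eta)$ is $\omega_{W_0}(\xi|_{W_0},\eta|_{W_0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\rho$ to be a sum of absolutely simple representations over $K'$, and let $O'\subset K'$ be a discrete valuation ring over $O$. The characteristic polynomials of all elements of $\rho(\Gamma)$ have coefficients in $O$. Hence each simple summand has traces in $O'$ and preserves a lattice. We may thus assume that $\rho$ takes values in $\GL_r(O')$. Intersecting invariant flags with the lattice triangularizes each $\rho(\gamma_c)$ over $O'$. So $\omega_W$ is the image of $\omega(\rho,h)\in\Omega^2_{O'/A}$, where $A$ is generated by the eigenvalues.

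In characteristic zero, the forms with logarithmic poles over $O'$ are obtained from those over $O$ by extension of scalars, and residues are multiplied by the ramification index. A form whose pullback to $O'$ is regular is therefore logarithmic over $O$ with zero residue, hence regular. This proves (1).

Dually, the derivations in (2) preserve $O'$ and its maximal ideal. They kill $A$, so $\omega_W(\xi,\eta)\in O'\cap K=O$. Its residue class is $\omega(\bar\rho)(\bar\xi,\bar\eta)$, where bars denote reduction. The character of $\bar\rho$ is that of the generic point of $W_0$. By Lemma \ref{lem:field}, $\omega(\bar\rho)$ is the pullback of $\omega_{W_0}$.
\end{proof}

\section{Poisson structures and symplectic leaves}\label{sec:leaves}

Throughout this section, $Z$ is a connected component of $M$ or of some $M_\lambda$. In Section \ref{subsec:strata}, we partition each fiber of $\chi\colon Z\to B$ into finitely many symplectic manifolds. We pass to the normalization in Section \ref{subsec:poisson} and specialize to prescribed monodromy in Section \ref{subsec:prescribed}.

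\subsection{Orbits of relative vector fields}\label{subsec:strata}

\begin{notation}
Let $\chi\colon V\to B$ be a morphism from a reduced scheme of finite type. Let $\D_V$ be the coherent sheaf of derivations of $\mathcal O_V$ over $B$. Its formation commutes with analytification and completion. Let $\D_V(p)\subset T_pV$ be the space of values at $p$ of its local sections, and put $d_V(p)=\dim\D_V(p)$. This function is lower semicontinuous, so
\[
V_{b,d}=\{p\in V\mid\chi(p)=b,\ d_V(p)=d\}
\]
is locally closed. We give it the reduced structure.
\end{notation}

\begin{recollection}[cf.\ \cite{Eph78}]\label{rec:product}
Let $d=d_V(p)$. Near $p$ there is an analytic isomorphism $V\simeq\Delta^d\times V'$, with $\Delta$ a disk, under which $\chi$ factors through $V'$. Indeed, if $\xi\in\D_V$ and $x\in\mathfrak m_p$ satisfy $\xi(x)(p)\neq0$, the flow of $\xi$ identifies $V$ with $\Delta\times\{x=0\}$, and one repeats this $d$ times. In these coordinates $d_V=d+d_{V'}$, so that $V_{b,d}\simeq\Delta^d\times V'_{b,0}$.
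\end{recollection}

\begin{proposition}\label{prop:strata}
Each $Z_{b,d}$ is smooth of pure dimension $d$, with tangent space $\D_Z(p)$ at $p$.
\end{proposition}

\begin{proof}
Let $p\in Z_{b,d}$, and write $Z\simeq\Delta^d\times Z'$ near $p$. We must show that $p$ is isolated in $Z'_{b,0}$.

Differentiating the action of Proposition \ref{prop:symmetries} gives a formal vector field $\theta$ on $Z$ at $p$. It vanishes at $p$, has invertible linear part, and satisfies
\begin{equation}\label{eq:euler}
\theta(y_{c,a,j})=2j\,y_{c,a,j}\qquad\text{for all }c,a,j.
\end{equation}
These are linear equations for $\theta$. Completion is faithfully flat, so their analytic solutions are dense among the formal ones. We may therefore take $\theta$ analytic, with the same linear part.

Let $p'$ be a nearby point with $\chi(p')=b$. The action at $p'$ gives a formal vector field $\theta_{p'}$ which vanishes at $p'$ and satisfies \eqref{eq:euler} for the same functions $y_{c,a,j}$. The difference $\theta-\theta_{p'}$ lies in the completion of $\D_Z$ at $p'$. Hence
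\begin{equation}\label{eq:tangent}
\theta(p')\in\D_Z(p').
\end{equation}

Let $\theta'$ be the component of $\theta$ along $Z'$, restricted to $\{0\}\times Z'$. At a point $p'\in Z'_{b,0}$, the space $\D_Z(p')$ is the tangent space of $\Delta^d$. So $\theta'(p')=0$ by \eqref{eq:tangent}. On the other hand, \eqref{eq:euler} implies $[\theta,\D_Z]\subset\D_Z$. The linear part of $\theta$ thus preserves $\D_Z(p)$, and induces an invertible map on $T_pZ/\D_Z(p)=T_pZ'$. This map is the linear part of $\theta'$. Hence $p$ is an isolated zero of $\theta'$.
\end{proof}

\begin{proposition}\label{prop:symplectic}
Let $W$ be a connected component of $Z_{b,d}$. Then $\omega_W$ is a symplectic form on $W$. In particular, $d$ is even.
\end{proposition}

\begin{proof}
The form is regular by Lemma \ref{lem:valuation}. We first note that $\sigma_p$ preserves the formal germ of $W$ at every $p\in W$. Indeed, the ideal of this germ is the radical of the ideal generated by the $y_{c,a,j}$ and the determinants $\det(\xi_k(x_l))$ of size $d+1$. Here $x_l\in\Oh_{Z,p}$, and the $\xi_k$ are continuous derivations killing all the $y_{c,a,j}$. This description is invariant under $\sigma_p$ by Proposition \ref{prop:symmetries}(1) and (2).

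Let $D\subset W$ be either $W$ itself or a prime divisor. For tuples $\lambda_i$ and integers $n_i>0$, consider the sum map
\[
s\colon\Pi\to M,\qquad(F_i)\mapsto\bigoplus_iF_i^{n_i},
\]
where $\Pi\subset\prod_iM^\circ_{\lambda_i}$ is the open set of pairwise non-isomorphic tuples. It is unramified by Proposition \ref{prop:symmetries}(3). Countably many such maps cover $\chi^{-1}(b)$. We can therefore choose one for which an irreducible component $D'$ of $s^{-1}(D)_{\mathrm{red}}$ dominates $D$. Put $W'=s^{-1}(W)_{\mathrm{red}}$, and let $p'=(p_i)$ be a general point of $D'$.

The map $s$ embeds the analytic germ of $W'$ at $p'$ into the smooth germ of $W$, and the image contains the germ of $D$. There are two cases:
\begin{enumerate}[(a)]
\item the germ of $W'$ has dimension $d$, and $W'\to W$ is \'etale at $p'$;
\item $D$ is a divisor, and $W'=D'$ near $p'$.
\end{enumerate}
In both cases $W'$ is smooth at $p'$.

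Along $W'$, the local systems $\Phi(F_i)$ are simple and their local monodromies have constant conjugacy classes. \'Etale locally they are thus given by representations as in Recollection \ref{rec:cup}. By Lemma \ref{lem:field}, the form $\omega_{W'}$ is closed near $p'$, and up to a nonzero constant its value at $p'$ is
\[
\big((u_i),(v_i)\big)\longmapsto\sum_in_i\langle df(u_i),df(v_i)\rangle.
\]
By Proposition \ref{prop:symmetries}(2) and (3), the germ of $W'$ is invariant under $(\sigma_{p_i})$. Given a nonzero tangent vector $(u_i)$ of $W'$, we may therefore take $v_i=d\sigma_{p_i}u_i$. By Proposition \ref{prop:symmetries}(4), the sum then lies in $\epsilon\,\mathbb R_{>0}$. So $\omega_{W'}$ is non-degenerate at $p'$.

Taking $D=W$ shows that $\omega_W$ is closed and generically non-degenerate, so $d$ is even. If $D$ is a divisor, case (b) is now excluded, since $D'$ has odd dimension. Thus $\omega_W$ is non-degenerate at the general point of every divisor. Its Pfaffian therefore has no zeros.
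\end{proof}

\subsection{The Poisson structure on the normalization}\label{subsec:poisson}

\begin{theorem}\label{thm:poisson}
Let $\tZ$ be a connected component of the normalization of $Z$. There is a unique Poisson structure on $\tZ$ whose symplectic leaves are the connected components $\Lambda$ of the sets $\tZ_{b,d}$, with the forms $\omega_\Lambda$. Each fiber of $\chi$ is a finite union of leaves, and the leaves are the orbits of the local flows of $\D_{\tZ}$. The normalization of the closure of each leaf has symplectic singularities. The Poisson structure does not depend on the general choice in Construction \ref{con:Phi}.
\end{theorem}

\begin{proof}
\textbf{Step 1: the sets $\Lambda$ are symplectic manifolds.}
Let $W$ be as in Proposition \ref{prop:symplectic}. Locally $Z\simeq\Delta^d\times Z'$ and $W\simeq\Delta^d\times\{p\}$. The normalization is the product of $\Delta^d$ with the normalization of $Z'$. So the reduced preimage of $W$ in $\tZ$ is \'etale over $W$. Call its connected components \emph{pieces}. The pieces are symplectic, and each fiber of $\chi$ on $\tZ$ is a finite disjoint union of them. The product structure also shows that $d_{\tZ}$ is constant on each piece and is at least its dimension.

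Hence $\tZ_{b,d}$ is a finite union of pieces of dimension at most $d$. By Recollection \ref{rec:product}, it is smooth of pure dimension $d$, with tangent spaces $\D_{\tZ}(p)$. Its connected components $\Lambda$ are therefore the orbits of the local flows of $\D_{\tZ}$. Each $\Lambda$ contains one dense piece. All pieces have even dimension, so the others have codimension at least $2$ in $\Lambda$. The form $\omega_\Lambda$ is regular by Lemma \ref{lem:valuation}(1) and symplectic on the dense piece. It is thus symplectic everywhere.

\medskip\noindent\textbf{Step 2: the locus of maximal rank.}
Let $K$ be the function field of $\tZ$, and let $e$ be its transcendence degree over $K_0$. Vector fields which are independent at one point are independent generically, so $d_{\tZ}\le e$. Each nonempty fiber of $\chi$ has dimension at least $e$, and so contains some $\Lambda$ of dimension $e$. Thus $e$ is even, and the open set $\tZ^\circ=\{d_{\tZ}=e\}$ is nonempty. Its complement meets each fiber in dimension at most $e-2$. This complement therefore has codimension at least $2$ in $\tZ$.

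\medskip\noindent\textbf{Step 3: compatibility of the forms.}
We claim that for local sections $\xi,\eta$ of $\D_{\tZ}$, the rational function $\omega_{\tZ}(\xi,\eta)$ is regular, and that
\begin{equation}\label{eq:restrict}
\omega_{\tZ}(\xi,\eta)|_\Lambda=\omega_\Lambda(\xi|_\Lambda,\eta|_\Lambda)\qquad\text{for every }\Lambda.
\end{equation}
By normality, regularity can be checked in the local ring $O$ of a prime divisor, with uniformizer $\varpi$. If $K_0\subset O$, it follows from Lemma \ref{lem:valuation}(1). Otherwise some function pulled back from $B$ has the form $u\varpi^m$, with $u$ a unit and $m>0$. Since $\xi$ kills this function, $m\,\xi(\varpi)/\varpi=-\xi(u)/u\in O$. The same holds for $\eta$, so Lemma \ref{lem:valuation}(2) applies.

It suffices to prove \eqref{eq:restrict} at the generic point of $\Lambda$, and we may assume that $\Lambda$ is not dense. The fields $\xi,\eta$ are tangent to $\Lambda$, so they preserve the ideal of $\overline\Lambda$. They lift to the blow-up of this ideal, and then to its normalization by Seidenberg's theorem \cite{Sei66}. There they preserve the ideal of the exceptional divisor, and hence the ideal of each of its components. Lemma \ref{lem:valuation}(2), applied to a component dominating $\overline\Lambda$, gives \eqref{eq:restrict}.

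\medskip\noindent\textbf{Step 4: the bracket.}
Let $p\in\tZ^\circ$, and choose sections $\xi_1,\dots,\xi_e$ of $\D_{\tZ}$ which are independent at $p$. They form a basis of $\on{Der}_{K_0}(K)$. By Step 3, the matrix $\omega_{\tZ}(\xi_k,\xi_l)$ is regular and invertible near $p$. So $\omega_{\tZ}$ is non-degenerate. For a local regular function $a$, define $H_a\in\on{Der}_{K_0}(K)$ by
\begin{equation}\label{eq:ham}
\omega_{\tZ}(\xi,H_a)=\xi(a)\qquad\text{for all }\xi\in\on{Der}_{K_0}(K).
\end{equation}
Inverting the matrix shows that $H_a$ is regular on $\tZ^\circ$, wherever $a$ is defined. By Step 2 and normality, it is a section of $\D_{\tZ}$. Put $\{a,a'\}=H_a(a')$.

The field $H_a$ is tangent to every $\Lambda$, and $\D_{\tZ}$ spans the tangent spaces of $\Lambda$. Restricting \eqref{eq:ham} by means of \eqref{eq:restrict} shows that $H_a|_\Lambda$ is the Hamiltonian vector field of $a|_\Lambda$ for $\omega_\Lambda$. So our bracket restricts on each $\Lambda$ to the bracket of a symplectic form. The Jacobi identity therefore holds at every point, and the $\Lambda$ are the symplectic leaves. These restrictions determine the bracket, which proves uniqueness.

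\medskip\noindent\textbf{Step 5: closures and choices.}
The closure $\overline\Lambda$ is preserved by the flows of $\D_{\tZ}$, so it is a finite union of leaves. By parity, $\overline\Lambda\setminus\Lambda$ has codimension at least $2$. By Lemma \ref{lem:valuation}(1), $\omega_\Lambda$ extends to every resolution of $\overline\Lambda$, and to the smooth locus of its normalization. On the latter it is non-degenerate outside codimension $2$, hence everywhere. So the normalization has symplectic singularities.

Finally, the general choices in Construction \ref{con:Phi} are parametrized by a connected variety, over which the curves $C$ form a topologically locally trivial family in $E^\circ$ or in $U$. Parallel transport preserves the cup products which describe the forms $\omega_\Lambda$ generically in the proof of Proposition \ref{prop:symplectic}. So these forms do not depend on the choice, and neither does the bracket.
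\end{proof}

\subsection{Perverse sheaves with prescribed monodromy}\label{subsec:prescribed}

\begin{theorem}\label{thm:prescribed}
The normalization of $M_\lambda$ has symplectic singularities. The normalization of $M^\circ_\lambda$ is smooth and symplectic.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:poisson} to a component $Z$ of $M_\lambda$. Since $\chi$ is constant, $\tZ$ is a finite union of leaves. It is therefore the closure of one of them, and has symplectic singularities.

Let $p\in\tZ$ lie over $M_\lambda^\circ$. Near $p$, the local systems $\Phi(F)$ are simple and their local monodromies have constant conjugacy classes. On a connected \'etale neighborhood of $p$, we can thus choose $\rho$ and $h_c$ as in Construction \ref{con:form}, with $b_c$ constant. This gives a K\"ahler form $\omega(\rho,h)=\sum_ka_k\,dx_k\wedge dx'_k$, with $a_k,x_k,x_k'$ regular, which restricts to $\omega_\Lambda$ on every leaf. At a point of $\Lambda$, the regular function
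\[
\sum_ka_k\{x_k,x'_k\}
\]
is the contraction of $\omega_\Lambda$ with its inverse. It thus equals $\frac12\dim\Lambda$, up to a fixed sign. A regular function with finitely many values on a connected variety is constant. So the leaf through $p$ has dimension $\dim\tZ$. It is therefore open, and $\tZ$ is smooth and symplectic at $p$.
\end{proof}

\begin{remark}
We leave two questions open. The first is whether $\widetilde M$ itself has rational singularities. Our argument controls the fibers of $\chi$ only with their reduced structure. The second is to determine when $M_\lambda$ comes from a shifted symplectic derived stack, as the leaves of \cite{CL26} do for a smooth divisor.
\end{remark}

\end{document}
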